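\documentclass[reqno,11pt]{amsart}
\usepackage[a4paper,margin=25mm]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\R}{\mathbb{R}}
\newcommand{\na}{\nabla^{\alpha}}
\newcommand{\pa}{\partial^{\alpha}}
\newcommand{\dO}{\partial\Omega}
\newcommand{\eps}{\varepsilon}
\newcommand{\nn}{\mathbf{n}}
\newcommand{\ee}{\mathbf{e}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\D}{\mathcal{D}}
\newcommand{\F}{\mathcal{F}}
\newcommand{\M}{\mathcal{M}}
\newcommand{\T}{\mathcal{T}}
\newcommand{\bW}{\overline{W}}
\newcommand{\jp}[1]{\langle #1\rangle}
\newcommand{\Div}{\operatorname{div}}
\newcommand{\sgn}{\operatorname{sgn}}

\title[Boundary behavior for the Riesz fractional $p$-Laplacian]{Boundary behavior for the Riesz fractional $p$-Laplacian: A logarithmic correction and the Pohozaev identity}
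\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
The Riesz fractional $p$-Laplacian is the Euler--Lagrange operator of the $L^p$-energy of the Riesz fractional gradient of order $\alpha\in(0,1)$. Its solutions are known to be regular in the interior, but for $p\neq2$ their profile at the boundary has remained open. We determine this profile for all smooth bounded domains, smooth data and $p\in(1,\infty)$. It is not the power $d^\alpha$ of the distance to the boundary, familiar from the fractional Laplacian and the Gagliardo fractional $p$-Laplacian, but $d^\alpha|\log d|^{2/p-1}$. We show that the quotient of the solution by this function has a limit at almost every boundary point, and prove a Pohozaev identity in which the limit appears with an explicit constant. As a consequence, $C^\alpha$-regularity up to the boundary fails for $p<2$ and Hopf's lemma fails for $p>2$, in every smooth bounded domain. The proofs rest on the passage between fractional and classical gradients, which reveals two linear equations of complementary orders on the two sides of the boundary.
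\end{abstract}

\maketitle

\section{Introduction}

Once a variational problem is known to have a solution, one of the first qualitative questions is how this solution attains its boundary values. The answer fixes the optimal global regularity. It also identifies the boundary quantity that measures the response of the energy to a change of the domain, and which therefore enters Pohozaev identities.

For the $p$-Laplacian on a smooth domain $\Omega\subset\R^n$, solutions with zero boundary values behave like the distance $d$ to $\dO$ \cite{Lie}, and the relevant quantity is the normal derivative \cite{PS}. For the fractional Laplacian $(-\Delta)^\alpha$, Ros-Oton \& Serra showed that $u/d^\alpha$ is continuous up to the boundary \cite{RS1} and takes over the role of the normal derivative in the Pohozaev identity \cite{RS2}; higher regularity is due to Grubb \cite{Gru}. The same profile governs the fractional $p$-Laplacian defined through the Gagliardo seminorm. For that operator, bounds by $d^\alpha$, Hopf's lemma and the regularity of $u/d^\alpha$ were obtained in \cite{IMS1,DQ,IMS2} by means of barriers and the comparison principle.

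\medskip

This paper concerns the nonlinear operator built on the Riesz fractional gradient $\na=\nabla I_{1-\alpha}$, where $I_{1-\alpha}$ is the Riesz potential. The gradient $\na$ is singled out by its invariance properties \cite{Sil}, and the associated calculus of variations was initiated by Shieh \& Spector \cite{SS1,SS2}. Given $\alpha\in(0,1)$ and $p\in(1,\infty)$, we consider the unique minimizer $u$ of
\begin{equation}\label{eq:F}
\F(\varphi)=\frac1p\int_{\R^n}|\na\varphi|^p\,dx-\int_\Omega f\varphi\,dx,\qquad \varphi\in S_0^{\alpha,p}(\Omega),
\end{equation}
where $S_0^{\alpha,p}(\Omega)$ consists of the $\varphi\in L^p(\R^n)$ with $\na\varphi\in L^p(\R^n;\R^n)$ that vanish outside $\Omega$. It is the weak solution of
\begin{equation}\label{eq:PDE}
-\Div^\alpha\big(|\na u|^{p-2}\na u\big)=f\quad\text{in }\Omega,\qquad u=0\quad\text{in }\R^n\setminus\Omega.
\end{equation}
For $p=2$, the operator in \eqref{eq:PDE} is $(-\Delta)^\alpha$.

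Interior regularity for this operator goes back to Schikorra, Shieh \& Spector \cite{SSS}. Global Besov estimates were derived by Borthagaray, Del Pezzo \& Rueda Ni\~no \cite{BDR}, and we refer to \cite{BCCMP,Ste} for recent work on homogenization and symmetrization. To our knowledge, the boundary profile of $u$ has not been determined for any $p\neq2$, not even on an interval, and no Pohozaev identity with a boundary term is known. The methods of the works quoted earlier do not apply: the equation is nonlinear, and no comparison principle is at our disposal.

Our starting point is the idea of Kreisbeck \& Sch\"onberger \cite{KS}, who characterize weak lower semicontinuity by moving between fractional and classical gradients with the identities
\begin{equation}\label{eq:translation}
\na u=\nabla I_{1-\alpha}u\qquad\text{and}\qquad\nabla u=(-\Delta)^{\frac{1-\alpha}2}\na u.
\end{equation}
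The first identity is also behind the interior theory of \cite{SSS}. Here we use both, on the two sides of $\dO$. They show that $\na u$ is harmonic for $(-\Delta)^{(1-\alpha)/2}$ outside $\Omega$, while the gradient part of the stress $|\na u|^{p-2}\na u$ solves a linear equation for $(-\Delta)^{(1+\alpha)/2}$ inside. Both equations have positive Poisson kernels, and this positivity replaces the comparison principle.

\medskip

Our first main result identifies the profile. We write $\nu$ for the outer unit normal and set
\[
\mu_\alpha=\frac1\pi\,\Gamma(1+\alpha)\cos\frac{\pi\alpha}2 .
\]
Limits and bounds along normal lines are understood up to null sets of the parameter $t$.

\begin{theorem}[Boundary behavior]\label{th:trace}
Let $n\geq1$, $\alpha\in(0,1)$, $p\in(1,\infty)$, let $\Omega\subset\R^n$ be a bounded $C^\infty$-domain and $f\in C^\infty(\overline\Omega)$. If $u$ solves \eqref{eq:PDE}, then
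\[
\T u(z)=\lim_{t\downarrow0}\frac{u(z-t\nu(z))}{t^\alpha\,|\log t|^{\frac2p-1}}
\]
exists for a.e.\ $z\in\dO$, and $\T u\in L^p(\dO)$. Moreover, for a.e.\ $z\in\dO$,
\begin{equation}\label{eq:gradlimit}
\lim_{t\to0}\frac{\na u(z-t\nu(z))}{\big|\log|t|\big|^{2/p}}=-\frac{p\mu_\alpha}2\,\T u(z)\,\nu(z).
\end{equation}
There is a $\delta=\delta(\alpha,p)>0$ such that $u(z-t\nu(z))=O(t^{\alpha+\delta})$ for a.e.\ $z$ with $\T u(z)=0$.
\end{theorem}

The second main result shows that $\T u$ is the correct substitute for the normal derivative.

\begin{theorem}[Pohozaev identity]\label{th:pohozaev}
In the setting of Theorem~\ref{th:trace},
\[
\int_\Omega u\Div(fx)\,dx-\frac{n-\alpha p}p\int_\Omega fu\,dx=c_{\alpha,p}\int_{\dO}|\T u|^p\,x\cdot\nu\,dS,
\]
where $c_{\alpha,p}=\frac{p-1}2\,\Gamma(1+\alpha)^2\big(\frac{p\mu_\alpha}2\big)^{p-2}$.
\end{theorem}

Two comments are in order. First, the logarithm disappears exactly for $p=2$, where we recover the identity of \cite{RS2} with its constant $\frac12\Gamma(1+\alpha)^2$. The exponent has a simple explanation. We prove a conservation law which forces $|\na u|^{p/2}$ to gain asymptotically the same amount on each dyadic layer, so that it grows linearly in $|\log d|$. The quotient $u/d^\alpha$ behaves like the derivative of $|\na u|$ with respect to $|\log d|$.

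Second, the new profile does occur. For $f\equiv1$, the left-hand side in Theorem~\ref{th:pohozaev} equals $(n+\alpha-\frac np)\|\na u\|_p^p>0$, so $\T u\neq0$ on a set of positive measure. Together with Theorem~\ref{th:trace}, this shows that the linear boundary theory extends to no other exponent.

\begin{corollary}\label{cor:torsion}
Let $\Omega$ be any bounded $C^\infty$-domain and let $u$ solve \eqref{eq:PDE} with $f\equiv1$. If $p<2$, then $u/d^\alpha\notin L^\infty(\Omega)$, and hence $u\notin C^{0,\alpha}(\R^n)$. If $p>2$, then $u/d^\alpha$ tends to zero along almost every inner normal, so that Hopf's lemma fails.
\end{corollary}

Section~\ref{sec:prelim} collects the tools, among them estimates obtained from variations of the domain. In Section~\ref{sec:connections}, we apply \eqref{eq:translation} and reduce \eqref{eq:PDE} to a system of two integral equations on almost every normal line. This system is analyzed in Section~\ref{sec:behavior}, which ends with the proof of Theorem~\ref{th:trace}. Theorem~\ref{th:pohozaev} is proved in Section~\ref{sec:pohozaev}.

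\section{Preliminaries and technical tools}\label{sec:prelim}

\subsection{Notation}
We keep the assumptions of Theorem~\ref{th:trace} throughout and extend $f$ to a function in $C_c^\infty(\R^n)$. With $p'$ the dual exponent, let
\[
\theta=\tfrac{1-\alpha}2,\qquad\gamma=\min\{p,p'\}\in(1,2],\qquad j(\xi)=|\xi|^{p-2}\xi,\qquad w=\na u,\qquad\sigma=j(w).
\]
From now on, $d$ is the signed distance to $\dO$, positive in $\Omega$, and $\nn=-\nu$. For $z\in\dO$, we abbreviate $g(z,t)=g(z+t\nn(z))$. Both theorems are invariant under dilations, so we may assume that $(z,t)$ are smooth coordinates for $|t|<6$. We fix $\chi\in C_c^\infty((-3,3))$ with $\chi=1$ on $[-2,2]$.

The Bessel potential spaces are denoted by $H^{a,q}$, the Hardy--Littlewood maximal operator by $\M$, and $\jp\xi=(1+|\xi|^2)^{1/2}$. We write $\simeq$ for two-sided bounds with constants.

The letter $\delta$ stands for an exponent in $(0,\theta)$ that depends only on $\alpha$ and $p$ and may be decreased finitely many times. The parameter $\eps>0$ is taken as small as needed in terms of $\alpha$ and $p$, and $\eps'$ denotes a multiple of $\eps$ by a factor depending only on $p$. Constants $C$ may depend on the data and on $\eps$.

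Let $V(\xi)=|\xi|^{(p-2)/2}\xi$ and $\D(\xi,\eta)=\frac1p|\xi|^p-\frac1p|\eta|^p-j(\eta)\cdot(\xi-\eta)$. It is standard (see e.g.~\cite{DE}) that
\begin{equation}\label{eq:V}
\D(\xi,\eta)\simeq(j(\xi)-j(\eta))\cdot(\xi-\eta)\simeq|V(\xi)-V(\eta)|^2\simeq(|\xi|+|\eta|)^{p-2}|\xi-\eta|^2.
\end{equation}
By H\"older's inequality, this implies for $0\le\zeta\le1$ and $g_1,g_2$ in a bounded subset of $L^p$ that
\begin{equation}\label{eq:mono}
\|\zeta(g_1-g_2)\|_p^{\max\{2,p\}}+\|\zeta(j(g_1)-j(g_2))\|_{p'}^{\max\{2,p'\}}\le C\int\zeta^2(j(g_1)-j(g_2))\cdot(g_1-g_2)\,dx.
\end{equation}

\subsection{Fractional calculus}
The operator $\na$ has the symbol $i\xi|\xi|^{\alpha-1}$, and $-\Div^\alpha$ is its adjoint. In one dimension, we write $\pa$. The space $S_0^{\alpha,p}(\Omega)$ is a closed subspace of $H^{\alpha,p}(\R^n)$, on which $\|\na\varphi\|_p$ is an equivalent norm \cite{SS1,KS}. The minimizer of \eqref{eq:F} satisfies
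\begin{equation}\label{eq:EL}
\int_{\R^n}\sigma\cdot\na\varphi\,dx=\int_{\R^n}f\varphi\,dx\qquad\text{for all }\varphi\in S_0^{\alpha,p}(\Omega).
\end{equation}
The fractional fundamental theorem of calculus \cite{SS1,CS} states for $U\in C_c^\infty(\R)$ that
\begin{equation}\label{eq:FTC}
U(x)=k_\alpha\int_\R\sgn(x-t)|x-t|^{\alpha-1}\pa U(t)\,dt,\qquad k_\alpha=\frac1{2\Gamma(\alpha)\sin(\pi\alpha/2)}.
\end{equation}
If $U\in H^{\alpha,p}(\R)$ has compact support, then $\pa U\in L^1\cap L^p$, and \eqref{eq:FTC} holds a.e.\ by mollification.

We use the calculus of classical pseudodifferential operators, their invariance under changes of coordinates, and their boundedness on $H^{a,q}$ for $1<q<\infty$ \cite{Tay}. Cutting off low frequencies writes $\na$ as such an operator of order $\alpha$ plus the convolution with a function all of whose derivatives are integrable. The second part maps $H^{-k,q}$ to $H^{k,q}$ for every $k$.

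\subsection{Poisson integrals}
Let $a\in(0,1)$. We recall two classical facts, see \cite{Lan,BB,Buc}. If $g\in L^1+L^\infty$ satisfies $(-\Delta)^ag=0$ in $B(x_0,2R)$ in the sense of distributions, then $g$ is smooth there, and
\begin{equation}\label{eq:harmonic}
|\nabla^kg|\le C_kR^{-k}\inf_{B(x_0,2R)}\M g\qquad\text{on }B(x_0,R),\quad k\geq0.
\end{equation}
If $g$ is smooth and bounded on $\R$, then for $t\in(0,2)$,
\begin{equation}\label{eq:Green}
\Big|g(t)-\frac{\sin\pi a}\pi\int_{\R\setminus(0,2)}\Big(\frac{t(2-t)}{y(y-2)}\Big)^a\frac{g(y)}{|t-y|}\,dy\Big|\le Ct^a\sup_{(0,2)}|(-\Delta)^ag|.
\end{equation}
The Poisson operator of a half-line is
\[
P_ag(t)=\frac{\sin\pi a}\pi\int_0^\infty\Big(\frac ty\Big)^a\frac{g(y)}{t+y}\,dy,\qquad t>0.
\]
Euler's beta integral gives
\begin{equation}\label{eq:powers}
P_a[y^\lambda](t)=\frac{\sin\pi a}{\sin\pi(a-\lambda)}\,t^\lambda\quad\text{for }a-1<\lambda<a,\qquad P_a[\log y](t)=\log t+\pi\cot\pi a.
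\end{equation}
In particular, $P_a1=1$.

\begin{lemma}\label{le:poisson}
Let $a\in(0,1)$, $r\in(1,\infty)$, $\beta\in(\frac1r,1)$, $q\in(\frac1{1-a},\infty)$ and $0<\lambda<\min\{a,\beta-\frac1r\}$. Suppose that $g\in L^q(\R)$ satisfies $(-\Delta)^ag=g_1$ in $(0,\infty)$ with $g_1\in H^{\beta-2a,r}(\R)$. Then, for a.e.\ $t\in(0,1)$,
\[
\big|g(t)-P_a[\one_{(0,1)}g(-\,\cdot)](t)\big|\le Ct^\lambda\big(\|g\|_q+\|g_1\|_{H^{\beta-2a,r}}\big).
\]
\end{lemma}

\begin{proof}
Normalize the bracket on the right to one. The function $G=(1+(-\Delta)^a)^{-1}g_1\in H^{\beta,r}(\R)$ is bounded and $\lambda$-H\"older continuous, so it satisfies the asserted estimate by \eqref{eq:powers}. The difference $g_0=g-G$ solves $(-\Delta)^ag_0=G$ in $(0,\infty)$. We apply \eqref{eq:Green} to mollifications of $g_0$ with kernels supported in $(-\infty,0)$. Since $aq'<1$, the kernel in \eqref{eq:Green} lies in $L^1\cap L^{q'}$, and \eqref{eq:Green} passes to $g_0$ for a.e.\ $t$. For $t<1$, the points $y\notin(-1,0)$ contribute $O(t^a)$. For $y\in(-1,0)$, the kernel differs from that of $P_a$, evaluated at $|y|$, by at most $Ct^a|y|^{-a}$, which again contributes $O(t^a)$.
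\end{proof}

\subsection{Variations of the domain}
The next two lemmas follow the difference quotient method of Savar\'e \cite{Sav}, cf.~also \cite{BDR}. Taking a one-sided derivative to detect a boundary term is the approach of \cite{RS2}.

For $X\in C_c^\infty(\R^n;\R^n)$ with flow $\Phi_h$, let $\tau_hg=g\circ\Phi_h$, $\Delta_hg=\tau_hg-g$ and $J_h=\det\nabla\Phi_h$, so that $\int\tau_hg=\int gJ_{-h}$. Both $C_X=[\na,X\cdot\nabla]$ and $[C_X,X\cdot\nabla]$ are bounded from $H^{\alpha,p}$ to $L^p$. Since $\frac d{dh}\tau_{-h}T\tau_h=\tau_{-h}[T,X\cdot\nabla]\tau_h$, we have in the corresponding operator norm
\begin{equation}\label{eq:comm}
\na\tau_h=\tau_h(\na+hC_X)+O(h^2),\qquad C_X\tau_h=\tau_hC_X+O(h).
\end{equation}
A change of variables now shows that
\begin{equation}\label{eq:Pi}
\Pi(X):=\frac d{dh}\Big|_{h=0}\F(\tau_hu)=\int_{\R^n}\sigma\cdot C_Xu-\frac1p|w|^p\Div X+u\Div(fX)\,dx
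\end{equation}
exists and is linear in $X$. For a positive $\omega\in C^\infty(\dO)$, we choose $X_\omega$ with $X_\omega(z,t)=\omega(z)\nu(z)$ for $|t|\le4$. For this field, $\tau_hg(z,t)=g(z,t-h\omega(z))$ if $|t|\le3$ and $h$ is small.

\begin{lemma}\label{le:outward}
If $X\cdot\nu>0$ or $X\cdot\nu\equiv0$ on $\dO$, then
\begin{equation}\label{eq:defect}
\Pi(X)=\lim_{h\downarrow0}\frac1h\int_{\R^n}\D(\tau_hw,w)\,dx.
\end{equation}
Moreover, $\Pi(X)=0$ if $X\cdot\nu\equiv0$, and
\begin{equation}\label{eq:Lq}
\int_{\dO}\|w(z,\cdot)\|_{L^q(-3,3)}^p\,dS(z)<\infty\qquad\text{for every }q<\infty.
\end{equation}
\end{lemma}

\begin{proof}
For $h>0$, we have $\tau_hu\in S_0^{\alpha,p}(\Omega)$, and \eqref{eq:EL} yields $\F(\tau_hu)-\F(u)=\int\D(\na\tau_hu,w)\,dx$. The fields $\na\tau_hu$ and $\tau_hw$ converge to $w$ in $L^p$ and differ by $O(h)$. The gradient of $\D(\cdot,\eta)$ is $j-j(\eta)$, and $j:L^p\to L^{p'}$ is continuous. Hence, exchanging the two fields changes the integral by $o(h)$, which proves \eqref{eq:defect}. If $X$ is tangential, then $\Pi(\pm X)\geq0$, so $\Pi(X)=0$.

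For $X_\omega$ with $\omega\equiv1$, \eqref{eq:defect} and \eqref{eq:V} give
\[
\int_{\dO}\int_{-3}^3|V(w)(z,t-h)-V(w)(z,t)|^2\,dt\,dS\le Ch
\]
for small $h>0$. Thus $V(w)\in L^2(\dO;H^{a,2}(-3,3))$ for all $a<\frac12$, and \eqref{eq:Lq} follows from the Sobolev embedding on an interval.
\end{proof}

\begin{lemma}\label{le:tangent}
If $X\cdot\nu\equiv0$ on $\dO$, then for $|h|\le1$,
\[
\|\Delta_hu\|_{H^{\alpha,p}}\le C|h|^{\min\{1,2/p\}}\qquad\text{and}\qquad\|\Delta_h\sigma\|_{p'}\le C|h|^{\min\{1,2/p'\}}.
\]
\end{lemma}

\begin{proof}
We may take $h>0$. Let $I=\int\Delta_h\sigma\cdot\Delta_hw\,dx$ and $m=\min\{\|\Delta_hw\|_p,\|\Delta_h\sigma\|_{p'}\}$. By \eqref{eq:mono}, $m^2\le CI$. Since $\Delta_hu\in S_0^{\alpha,p}(\Omega)$, we infer from \eqref{eq:comm} that
\begin{equation}\label{eq:CX}
\|\Delta_hu\|_{H^{\alpha,p}}+\|\Delta_hC_Xu\|_p\le C(\|\Delta_hw\|_p+h).
\end{equation}
For $g\in\{w,C_Xu\}$ and $\|\zeta\|_{C^1}\le1$, it follows that
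\begin{equation}\label{eq:either}
\Big|\int\zeta\sigma\cdot\Delta_{\pm h}g\,dx\Big|\le C(m+h).
\end{equation}
Indeed, one may either use \eqref{eq:CX}, or move the difference onto $\zeta\sigma$ by a change of variables.

We test \eqref{eq:EL} with $\varphi=\Delta_hu+\Delta_{-h}u$. As $f$ is smooth, $\int f\varphi\,dx=O(h^2)$, and by \eqref{eq:comm},
\[
\na\varphi=\Delta_hw+\Delta_{-h}w+h(\Delta_h-\Delta_{-h})C_Xu+O(h^2)\qquad\text{in }L^p.
\]
On the other hand, a change of variables gives
\[
I=-\int\sigma\cdot(\Delta_hw+\Delta_{-h}w)\,dx-\int(J_{-h}-1)\,\sigma\cdot\Delta_{-h}w\,dx.
\]
With \eqref{eq:either}, we obtain $I\le Ch(m+h)$, and therefore $I\le Ch^2$. The claim follows from \eqref{eq:mono} and \eqref{eq:CX}.
\end{proof}

What matters below is that the two exponents in Lemma~\ref{le:tangent} exceed $1/p$ and $1/p'$, respectively.

\section{Connections with classical gradients and reduction to normal lines}\label{sec:connections}

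We first record what \eqref{eq:translation} says about the solution. Let $\sigma_\nabla\in L^{p'}(\R^n;\R^n)$ be the gradient part of $\sigma$, obtained with the multiplier $\xi\otimes\xi/|\xi|^2$. Note that $\Div\sigma_\nabla=\Div\sigma$.

\begin{lemma}\label{le:translate}
There is a $v\in W^{1,p}_{loc}(\R^n)$ with $\nabla v=w$. Moreover, in the sense of distributions,
\[
(-\Delta)^\theta w=0\quad\text{in }\R^n\setminus\overline\Omega\qquad\text{and}\qquad(-\Delta)^{1-\theta}\sigma_\nabla=\nabla f\quad\text{in }\Omega.
\]
\end{lemma}

\begin{proof}
The existence of $v$ is \cite[Proposition~3.1\,$(i)$]{KS}. The first equation follows from $(-\Delta)^\theta w=\nabla u$. For the second, let $\varphi\in C_c^\infty(\Omega;\R^n)$. Comparing symbols and using \eqref{eq:EL}, we find
\[
\int\sigma_\nabla\cdot(-\Delta)^{1-\theta}\varphi\,dx=-\int\sigma\cdot\na\Div\varphi\,dx=\int\nabla f\cdot\varphi\,dx.\qedhere
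\]
\end{proof}

A first consequence is that only a thin layer around $\dO$ contributes to \eqref{eq:defect}.

\begin{lemma}\label{le:away}
Let $X\in C_c^\infty(\R^n;\R^n)$ and $\eps\in(0,1)$. If $\rho\in(0,1)$ and $h/\rho>0$ is sufficiently small, then
\[
\int_{\{|d|>\rho\}}\D(\tau_hw,w)\,dx\le Ch^\gamma\rho^{1-\gamma-\eps}.
\]
\end{lemma}

\begin{proof}
Let $d_1=\min\{|d|,1\}$ and $\Lambda=1+(\M w)^p+(\M\sigma_\nabla)^{p'}$. By \eqref{eq:Lq}, the function $|w|^p=|\sigma|^{p'}$ is integrable against the $A_1$-weight $d_1^{\eps-1}$. The weighted bounds for maximal functions and singular integrals \cite{Gra} then show that $\Lambda d_1^{\eps-1}\in L^1_{loc}(\R^n)$. By a Whitney covering of the support of $X$, it therefore suffices to prove
\begin{equation}\label{eq:whitney}
\int_{B(x_0,R)}\D(\tau_hw,w)\,dx\le C\Big(\frac hR\Big)^\gamma\int_{B(x_0,5R)}\Lambda\,dx,\qquad R=\frac{d_1(x_0)}{20},
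\end{equation}
for small $h/R$.

\medskip

\textit{Case $x_0\notin\overline\Omega$.} Lemma~\ref{le:translate} and \eqref{eq:harmonic} give $|w|+R|\nabla w|\le C\inf_{B(x_0,5R)}\M w$ on $B(x_0,2R)$. Since $\D(\xi,\eta)\le C(|\xi|+|\eta|)^{p-\gamma}|\xi-\eta|^\gamma$, this implies \eqref{eq:whitney}.

\medskip

\textit{Case $x_0\in\Omega$.} The field with Fourier transform $i\xi|\xi|^{-1-\alpha}\hat f$ has bounded derivatives of all orders. Subtracting it from $\sigma_\nabla$, we can apply \eqref{eq:harmonic}. Hence $v$ solves the classical equation $\Div j(\nabla v)=g$ in $B(x_0,5R)$ with
\[
|\nabla g|\le CR^{-2}\Big(1+\inf_{B(x_0,5R)}\M\sigma_\nabla\Big).
\]
We rescale to $R=1$ and divide $w$ by the $p$-th root of the mean of $\Lambda$ over this ball. Then $\|w\|_{L^p}+\|\nabla g\|_{L^\infty}\le C$ on $B(x_0,5)$.

Let $\zeta\in C_c^\infty(B(x_0,4);[0,1])$ equal one on $B(x_0,3)$, and let $\Delta^y$ be the difference operator for the translation by $y$, $|y|\le1$. Testing the equation for $\Delta^y\sigma$ with $\zeta^2\Delta^yv$ and using \eqref{eq:mono} yields
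\[
I:=\int\zeta^2\Delta^y\sigma\cdot\Delta^yw\,dx\le C|y|^2+C|y|\,\|\zeta\Delta^y\sigma\|_{p'}\le C|y|^2+C|y|\,I^{1/\max\{2,p'\}}.
\]
Thus $\|\Delta^yV(w)\|_{L^2(B(x_0,3))}^2\le CI\le C|y|^\gamma$. The mollification $V_\ell$ of $V(w)$ at scale $\ell\le1$ consequently satisfies $\|V(w)-V_\ell\|_{L^2}+\ell\|\nabla V_\ell\|_{L^2}\le C\ell^{\gamma/2}$ on $B(x_0,2)$. The rescaled flow moves points by at most $Ch/R$, so the choice $\ell=h/R$ gives \eqref{eq:whitney}.
\end{proof}

The main result of this section is a version of Lemma~\ref{le:translate} on single normal lines.

\begin{proposition}\label{prop:reduction}
For every small $\eps>0$, there are a function $N\in L^p(\dO)$ with $N\geq1$ and a constant $C$ such that the following holds for a.e.\ $z\in\dO$, with
\[
U(t)=\frac{\chi(t)u(z,t)}{N(z)}\qquad\text{and}\qquad W(t)=\frac{w(z,t)\cdot\nn(z)}{N(z)}.
\]
\begin{enumerate}
\item[$(i)$] $U\in H^{\alpha,p}(\R)$, and $\chi W-\pa U$ is bounded and $\delta$-H\"older continuous on $\R$.
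\item[$(ii)$] There is a vector $\ee\perp\nn(z)$ with $|\ee|\le C$ such that for a.e.\ $|t|<1$,
\[
\Big|\frac{w(z,t)}{N(z)}-\ee-W(t)\nn(z)\Big|\le C|t|^\delta\qquad\text{and}\qquad|W(t)|\le C|t|^{-\eps}.
\]
\item[$(iii)$] Let $F(\xi)=\frac1p(|\ee|^2+\xi^2)^{p/2}$, $\phi=\one_{(0,1)}W$ and $\psi=\one_{(0,1)}F'(W(-\,\cdot))$. Then, for a.e.\ $t\in(0,1)$,
\[
|W(-t)-P_\theta\phi(t)|+|F'(W(t))-P_{1-\theta}\psi(t)|\le Ct^\delta.
\]
\end{enumerate}
\end{proposition}

\begin{proof}
We cover $\dO$ by finitely many patches and work in coordinates $(y',t)$, where $y'\in\R^{n-1}$ parametrizes a neighborhood of one patch. The dual variables are $\xi=(\xi',\xi_n)$. For $n=1$, the variables $y'$ and $\xi'$ are absent. Let $\zeta=\zeta_0(y')\chi(t)$ be a cut-off function with $\zeta_0=1$ on the patch, and let $\zeta_1$ be a cut-off function in the chart that equals one near the support of $\zeta$. We extend $\nn(y')$ from a neighborhood of the support of $\zeta_0$ to a smooth function with compact support.

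Fix $\beta\in(\frac1p,\min\{1,\frac2p\})$ and $\beta'\in(\frac1{p'},\min\{1,\frac2{p'}\})$. Translations in $y'$ are locally flows of tangential fields. Hence, Lemma~\ref{le:tangent} gives
\begin{equation}\label{eq:tangreg}
\jp{\nabla'}^\beta(\tilde\zeta u)\in H^{\alpha,p}(\R^n)\qquad\text{and}\qquad\jp{\nabla'}^{\beta'}(\tilde\zeta\sigma)\in L^{p'}(\R^n)
\end{equation}
for every smooth $\tilde\zeta$ with compact support in the chart. We write $L^qH^{a,q}$ for $L^q(\R^{n-1};H^{a,q}(\R))$.

\medskip

\textit{Step 1: Multipliers.} Let $\mathfrak M$ be the algebra of symbols that remain bounded under any number of applications of the operators $\xi_k\partial_{\xi_k}$. By the Marcinkiewicz theorem \cite{Gra}, they are $L^q$-multipliers for $1<q<\infty$. Put
\[
m_n=\frac{\jp{\xi_n}}{\jp\xi},\qquad m'=\frac{\jp{\xi'}}{\jp\xi},\qquad M=\frac{1-i\xi_n}{\jp{\xi'}-i\xi_n}.
\]
For $a\geq0$ and $k<n$, the algebra $\mathfrak M$ contains
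\[
m_n^a,\quad (m')^a,\quad\frac{\xi_n}{\jp{\xi_n}},\quad\frac{\xi_k}{\jp{\xi'}},\quad\frac M{m_n},\quad\frac{1-M}{m'},\quad\frac{1-m_n^a}{m'}.
\]
For the last symbol, note that $1-m_n^2=|\xi'|^2/\jp\xi^2$, and that $(1-m_n^a)/(1-m_n^2)$ is bounded with all derivatives as a function of $\log m_n\le0$.

The operator with symbol $M$ preserves the property of vanishing on $\{t>0\}$, because
\[
(\jp{\nabla'}-\partial_t)^{-1}g(\cdot,t)=\int_0^\infty e^{-s\jp{\nabla'}}g(\cdot,t+s)\,ds.
\]
Operators of this kind are a standard device in the linear theory, see \cite{Gru}. Finally, $\partial_t\jp{\partial_t}^{\alpha-1}-\pa_t$ maps $L^q(\R)$ to $H^{1,q}(\R)$, being of order $\alpha-2$ up to a smoothing convolution.

\medskip

\textit{Step 2: The fractional gradient.} In our coordinates, $\zeta\na\zeta_1$ is a classical pseudodifferential operator of order $\alpha$. As $\nabla t=\nn$, its principal symbol at $\xi'=0$ is $i\zeta\xi_n|\xi_n|^{\alpha-1}\nn$. A smooth homogeneous symbol vanishing at $\xi'=0$ is a combination of $\xi_1,\dots,\xi_{n-1}$ with smooth homogeneous coefficients. Therefore,
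\begin{equation}\label{eq:split}
\zeta\na\zeta_1=\nn\,\partial_t\jp\nabla^{\alpha-1}\zeta+\sum_{k<n}R_k\partial_k+R_0
\end{equation}
with operators $R_0,\dots,R_{n-1}$ of order $\alpha-1$.

We apply \eqref{eq:split} to $\zeta_1u$. The left-hand side is then $\zeta w$ up to a function in $C_c^\infty$. By \eqref{eq:tangreg} and Step~1, $\partial_k(\zeta_1u)\in H^{\alpha+\beta-1,p}$ for $k<n$, so the remainders lie in $H^{\beta,p}(\R^n)\subset L^pH^{\beta,p}$. Furthermore,
\[
\xi_n\big(\jp{\xi_n}^{\alpha-1}-\jp\xi^{\alpha-1}\big)\frac{\jp{\xi_n}^\beta}{\jp\xi^\alpha\jp{\xi'}^\beta}=\frac{\xi_n}{\jp{\xi_n}}\,\frac{1-m_n^{1-\alpha}}{m'}\,m_n^{\alpha+\beta}(m')^{1-\beta}\in\mathfrak M.
\]
Using \eqref{eq:tangreg} again, we conclude that
\begin{equation}\label{eq:line1}
\zeta w=\nn\,\pa_t(\zeta u)+g\qquad\text{with }g\in L^pH^{\beta,p}.
\end{equation}

\textit{Step 3: The stress.} Let $S=\zeta\sigma\cdot\nn$. The distribution $Q=\zeta(\Div^\alpha\sigma+f)$ vanishes on $\{t>0\}$. The analogue of \eqref{eq:split} for $\Div^\alpha$, together with \eqref{eq:tangreg}, gives
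\[
Q=\partial_t\jp\nabla^{\alpha-1}S+Q_1\qquad\text{with }Q_1\in H^{\beta'-\alpha,p'}(\R^n).
\]
We apply $M$. Since $Mm_n^{\beta'-\alpha}\in\mathfrak M$, we have $MQ_1\in L^{p'}H^{\beta'-\alpha,p'}$. Also,
\[
\xi_n\big(\jp{\xi_n}^{\alpha-1}-M\jp\xi^{\alpha-1}\big)\frac{\jp{\xi_n}^{\beta'-\alpha}}{\jp{\xi'}^{\beta'}}=\frac{\xi_n}{\jp{\xi_n}}\,\frac{1-Mm_n^{1-\alpha}}{m'}\,m_n^{\beta'}(m')^{1-\beta'}\in\mathfrak M.
\]
As $MQ$ vanishes on $\{t>0\}$, it follows that
\begin{equation}\label{eq:line2}
\pa_tS=G\quad\text{on }\{t>0\}\qquad\text{with }G\in L^{p'}H^{\beta'-\alpha,p'}.
\end{equation}

\textit{Step 4: Restriction to lines.} The relations \eqref{eq:line1} and \eqref{eq:line2} hold on the normal line through a.e.\ point $z$ of the patch. With $q$ large depending on $\eps$, let
\[
N(z)=1+\|w(z,\cdot)\|_{L^q(-3,3)}+\|\sigma(z,\cdot)\|_{L^q(-3,3)}^{\frac1{p-1}}+\|g(z,\cdot)\|_{H^{\beta,p}}+\|G(z,\cdot)\|_{H^{\beta'-\alpha,p'}}^{\frac1{p-1}}.
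\]
This function is $p$-integrable by \eqref{eq:Lq}. We divide $u,w,g$ by $N(z)$ and $S,G$ by $N(z)^{p-1}$, without changing the notation. Since $\beta>1/p$, \eqref{eq:line1} implies $(i)$. It also shows that the tangential part of $w(z,\cdot)$ is H\"older continuous. If $\ee$ is its value at $t=0$, we obtain the first estimate in $(ii)$.

The identities \eqref{eq:translation} in one dimension turn \eqref{eq:line1} and \eqref{eq:line2} into
\[
(-\Delta)^\theta(\chi W)=(-\Delta)^\theta(g\cdot\nn)\quad\text{in }(-\infty,0),\qquad(-\Delta)^{1-\theta}S=-\partial_tG\quad\text{in }(0,\infty).
\]
Lemma~\ref{le:poisson} applies to both equations and yields, for a.e.\ $t\in(0,1)$,
\begin{equation}\label{eq:pre}
|W(-t)-P_\theta\phi(t)|+\big|S(t)-P_{1-\theta}[\one_{(0,1)}S(-\,\cdot)](t)\big|\le Ct^\delta.
\end{equation}
By H\"older's inequality, $|W(-t)|+|S(t)|\le Ct^{-1/q}$. Since $S=|w|^{p-2}W$ and $|w|\le|W|+C$, we have $|W|^{p-1}\le C(1+|S|)$. This gives the second estimate in $(ii)$. Finally, $F'(W)=j(\ee+W\nn)\cdot\nn$, so $(ii)$ implies $|S-F'(W)|\le C|t|^{\delta(\gamma-1)-\eps'}$. After decreasing $\delta$, part $(iii)$ follows from \eqref{eq:pre} and \eqref{eq:powers}.
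\end{proof}

\section{Characterization of the boundary behavior}\label{sec:behavior}

We fix a point $z$ as in Proposition~\ref{prop:reduction} and keep the notation introduced there. Let $F^*$ be the convex conjugate of $F$, and set
\[
b=(F^*)'=(F')^{-1},\qquad\Psi(\xi)=\int_0^\xi\sqrt{F''(\eta)}\,d\eta,\qquad\D_F(\xi,\eta)=F(\xi)-F(\eta)-F'(\eta)(\xi-\eta).
\]
Since $F''(\xi)\simeq(|\ee|+|\xi|)^{p-2}$, we have
\begin{equation}\label{eq:DF}
\D_F(\xi,\eta)=\D(\ee+\xi\nn,\ee+\eta\nn)\simeq|\Psi(\xi)-\Psi(\eta)|^2.
\end{equation}
On $[-R,R]$ with $R\geq1$, the functions $F'$ and $b$ are H\"older continuous with exponent $\gamma-1$, and $\Psi$ and $\Psi\circ b$ with exponent $\gamma/2$. The constants are bounded by $C$ times a power of $R$ that depends only on $p$.

Let $A=P_\theta\phi$ and $B=P_{1-\theta}\psi$. These functions are smooth on $(0,\infty)$, and by \eqref{eq:powers},
\begin{equation}\label{eq:AB}
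|A^{(k)}(t)|+|B^{(k)}(t)|\le Ct^{-k-\eps'}\qquad\text{for }0<t\le2,\quad k=0,1,2.
\end{equation}
We replace $W$ by
\[
\bW(t)=\begin{cases}A(-t)&\text{for }t<0,\\ b(B(t))&\text{for }t>0,\end{cases}\qquad\text{and put}\qquad Y=\Psi(\bW).
\]
Proposition~\ref{prop:reduction} shows that
\begin{equation}\label{eq:error}
|W-\bW|+|F'(W)-F'(\bW)|\le C|t|^\delta\qquad\text{a.e.\ in }(-1,1).
\end{equation}
The one-dimensional counterpart of the integral in \eqref{eq:defect} is
\[
E(h)=\int_{-1}^{1+h}\D_F\big(\bW(t-h),\bW(t)\big)\,dt,\qquad0<h\le1.
\]
Its expansion is the conservation law mentioned in the introduction. It holds because the orders $\theta$ and $1-\theta$ add up to one.

\begin{lemma}\label{le:conservation}
There is a number $H\in[0,C]$ such that $|E(h)-Hh|\le Ch^{1+\delta}$ for $0<h\le1$. The constant $C$ is independent of $z$.
\end{lemma}

\begin{proof}
\textit{Step 1.} We claim that
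\[
\mathcal J(h)=\int_0^1\phi(t)B(t+h)\,dt+\int_0^1\psi(t)A(t+h)\,dt+\int_0^hA(h-t)B(t)\,dt
\]
does not depend on $h\geq0$. Let $c=\sin(\pi\theta)/\pi$. By Fubini's theorem,
\[
\mathcal J(h)=c\int_0^1\!\!\int_0^1\frac{\phi(x)\psi(y)}{x^\theta y^{1-\theta}}\bigg[\frac{x^\theta(x+h)^{1-\theta}+y^{1-\theta}(y+h)^\theta}{x+y+h}+c\int_0^h\frac{t^{1-\theta}(h-t)^\theta\,dt}{(x+h-t)(y+t)}\bigg]dx\,dy.
\]
Consider the branch of $\Theta(s)=s^{1-\theta}(s-h)^\theta$ on $\mathbb C\setminus[0,h]$ with $\Theta(s)=s-\theta h+o(1)$ at infinity. Cauchy's formula gives
\[
\Theta(s)=s-\theta h+c\int_0^h\frac{t^{1-\theta}(h-t)^\theta}{t-s}\,dt.
\]
The first term in the square bracket is the difference quotient of $\Theta$ between $x+h$ and $-y$. By the last formula, it equals one minus the second term. So the bracket is identically one, and the claim follows.

\medskip

\textit{Step 2.} We split $E(h)$ into the integrals over $(-1,0)$, $(0,h)$ and $(h,1+h)$. Using
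\[
\D_F(\xi,b(\eta))=F(\xi)+F^*(\eta)-\xi\eta\qquad\text{and}\qquad\D_F(b(\eta_0),b(\eta_1))=\D_{F^*}(\eta_1,\eta_0),
\]
we obtain
\begin{align*}
E(h)={}&\int_1^{1+h}F(A)+F^*(B)\,dt-\int_0^hA(h-t)B(t)\,dt\\
&-\int_0^1F'(A(t))\big(A(t+h)-A(t)\big)\,dt-\int_0^1b(B(t))\big(B(t+h)-B(t)\big)\,dt.
\end{align*}
Adding $\mathcal J(h)-\mathcal J(0)=0$ leads to
\[
E(h)=\int_1^{1+h}F(A)+F^*(B)\,dt+\int_0^1r_1(t)\big(A(t+h)-A(t)\big)+r_2(t)\big(B(t+h)-B(t)\big)\,dt,
\]
where $r_1=\psi-F'(A)$ and $r_2=\phi-b(B)$ are $O(t^\delta)$ by \eqref{eq:error}. In view of \eqref{eq:AB},
\[
|A(t+h)-A(t)-hA'(t)|\le Ct^{-\eps'}\min\{h/t,(h/t)^2\}\le Ct^{-\eps'}(h/t)^{1+\delta/2},
\]
and likewise for $B$. For $\eps'<\delta/2$, it follows that $E(h)=Hh+O(h^{1+\delta/2})$ with
\[
H=F(A(1))+F^*(B(1))+\int_0^1r_1A'+r_2B'\,dt\le C.
\]
Since $E\geq0$, also $H\geq0$.
\end{proof}

Next, we derive scale-invariant bounds for $Y$. In the rest of this section, constants may depend on $z$.

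\begin{lemma}\label{le:compact}
If $0<|t_1|,|t_2|\le2$, then
\begin{align}
|Y(t_1)-Y(t_2)|&\le C\big(1+\big|\log|t_1/t_2|\big|\big),\label{eq:log}\\
|Y(t_1)-Y(t_2)|&\le C|t_1/t_2-1|^{\gamma/2}\qquad\text{if }\tfrac12\le t_1/t_2\le2.\label{eq:holder}
\end{align}
\end{lemma}

\begin{proof}
By Lemma~\ref{le:conservation} and \eqref{eq:DF}, $\int_I\int_I|Y(t)-Y(t')|^2\,dt\,dt'\le C|I|^2$ for all intervals $I\subset(-\frac12,\frac12)$, so $Y$ has bounded mean oscillation there. Let $m_t$ be the mean of $Y$ over $(-t,t)$. The John--Nirenberg inequality gives, for $t,t'\in(0,\frac12]$,
\begin{equation}\label{eq:JN}
|m_t|\le C|\log t|\qquad\text{and}\qquad\frac1{t'}\int_{-t'}^{t'}|Y-m_t|^3\,dy\le C\big(1+|\log(t'/t)|\big)^3.
\end{equation}
We also need two elementary estimates. For $y=\Psi(\xi)$ and $y_0=\Psi(\xi_0)$,
\begin{equation}\label{eq:elementary}
\begin{aligned}
|\xi-\xi_0|&\le C(1+|y_0|)^{\frac2p-1}(1+|y-y_0|)^3,\\
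|F'(\xi)-F'(\xi_0)|&\le C(1+|y_0|)^{\frac2{p'}-1}(1+|y-y_0|)^3.
\end{aligned}
\end{equation}
If $|y_0|\geq1$ and $|y-y_0|\le|y_0|/2$, they follow from the mean value theorem. Otherwise, one uses $1+|y|+|y_0|\le C(1+|y-y_0|)$.

Let $t$ be small and $\xi_0=\Psi^{-1}(m_t)$. The kernel of $P_\theta$ dominates its image under $t\partial_t$, and $P_\theta1=1$. Hence,
\[
|A(t)-\xi_0|+t|A'(t)|\le CP_\theta[|\phi-\xi_0|](t).
\]
Restricting the integration to $(0,\frac12)$ and replacing $\phi$ by $\bW$ causes an error $O(t^\delta)$, by \eqref{eq:error}. The kernel is at most $C2^{-k}t^{-1}\min\{2^{-k\theta},2^{k(1-\theta)}\}$ on $(2^kt,2^{k+1}t)$. Summing over $k$ with \eqref{eq:JN} and \eqref{eq:elementary}, and arguing in the same way for $B$, we find
\begin{align*}
|A(t)-\xi_0|+t|A'(t)|&\le C(1+|m_t|)^{\frac2p-1},\\
|B(t)-F'(\xi_0)|+t|B'(t)|&\le C(1+|m_t|)^{\frac2{p'}-1}.
\end{align*}
Here the errors $O(t^\delta)$ were absorbed with the first bound in \eqref{eq:JN}.

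If $|m_t|$ is large, then $|A(t)|\simeq|m_t|^{2/p}$ and $|B(t)|\simeq|m_t|^{2/p'}$, and the chain rule gives $|Y(\pm t)-m_t|+t|Y'(\pm t)|\le C$. If $|m_t|$ is below a fixed constant, then $A$, $B$, $tA'$ and $tB'$ are bounded, and we use the H\"older continuity of $\Psi$ and $\Psi\circ b$. As $m_t$ varies by a bounded amount when $t$ changes by a factor of at most two, we obtain \eqref{eq:holder} and $|Y(\pm t)-m_t|\le C$ in both cases. Then \eqref{eq:log} follows from \eqref{eq:JN}. For arguments bounded away from zero, one uses \eqref{eq:AB}.
\end{proof}

The blow-up limits of $Y$ turn out to be multiples of
\[
Z_0(t)=-\log|t|+\pi\tan(\pi\alpha/2)\,\one_{(0,\infty)}(t).
\]

\begin{proposition}\label{prop:asymptotics}
There is a $K\in\R$ such that
\begin{equation}\label{eq:K}
\lim_{t\to0}\frac{\bW(t)}{\big|\log|t|\big|^{2/p}}=K\qquad\text{and}\qquad H=\frac{2\pi^2(p-1)}{p^2\cos^2(\pi\alpha/2)}|K|^p.
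\end{equation}
If $K=0$, then $\bW$ extends to a $\delta$-H\"older continuous function on $(-\frac12,\frac12)$. If $K\neq0$, then
\begin{equation}\label{eq:fine}
\lim_{h\downarrow0}\frac{\bW(ht)-\bW(-h)}{|\log h|^{2/p-1}}=\frac{2K}pZ_0(t)\qquad\text{for all }t\neq0,
\end{equation}
and the quotient is bounded in modulus by $C(1+|\log|t||)^3$ for small $h$ and $|ht|\le1$.
\end{proposition}

\begin{proof}
If $H=0$, then $E(h)\le Ch^{1+\delta}$. By Campanato's criterion, $Y$ is H\"older continuous on $(-\frac12,\frac12)$, and so is $\bW=\Psi^{-1}(Y)$. The statement then holds with $K=0$. Assume from now on that $H>0$.

Let $Z_h(t)=Y(ht)-Y(-h)$. By Lemma~\ref{le:compact}, $|Z_h(t)|\le C(1+|\log|t||)$ for $|ht|\le2$, and every sequence $h_k\downarrow0$ has a subsequence along which $Z_h$ converges locally uniformly in $\R\setminus\{0\}$. Moreover, the integrand in
\begin{equation}\label{eq:scaledE}
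\frac{E(h)}h=\int_{-1/h}^{1+1/h}\D_F\big(\bW(h(t-1)),\bW(ht)\big)\,dt
\end{equation}
is bounded by $C|t|^{-\gamma}$ for $|t|\geq2$, and by $C(1+\log^2|t|+\log^2|t-1|)$ for $|t|<2$. So dominated convergence applies to \eqref{eq:scaledE}, whose left-hand side tends to $H$.

\medskip

\textit{Step 1: $Y$ is unbounded near zero.} Suppose not. Choose $t_k\to0$ with $\bW(t_k)\to L:=\limsup_{t\to0}\bW(t)$. Along a subsequence, $\bW(|t_k|\,\cdot)$ converges to a continuous function $W_\infty\le L$ on $\R\setminus\{0\}$ that equals $L$ at $1$ or at $-1$. By \eqref{eq:error} and the scale invariance of the Poisson operators,
\[
W_\infty(-t)=P_\theta[W_\infty](t)\qquad\text{and}\qquad F'(W_\infty(t))=P_{1-\theta}[F'(W_\infty(-\,\cdot))](t)\qquad\text{for }t>0.
\]
The kernels are positive with integral one, and $F'$ is strictly increasing. Therefore $W_\infty\equiv L$, and \eqref{eq:scaledE} gives $H=0$, a contradiction.

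\medskip

\textit{Step 2: Blow-ups at large values.} Let $h_k\downarrow0$ be such that $|Y(-h_k)|\to\infty$ and $Z_{h_k}\to Z$. We claim that
\begin{equation}\label{eq:c0}
Z=\pm c_0Z_0,\qquad\text{where }c_0>0\text{ is defined by }H=\frac{\pi^2c_0^2}{2\cos^2(\pi\alpha/2)}.
\end{equation}
Let $\xi_k=\bW(-h_k)$. Then $\bW(h_kt)/\xi_k\to1$ for $t\neq0$, and $F''(\xi)\sim(p-1)|\xi|^{p-2}$ as $|\xi|\to\infty$. By the mean value theorem,
\begin{equation}\label{eq:linearize}
\sqrt{F''(\xi_k)}\,\big(\bW(h_kt)-\xi_k\big)\to Z(t)\qquad\text{and}\qquad\frac{F'(\bW(h_kt))-F'(\xi_k)}{\sqrt{F''(\xi_k)}}\to Z(t).
\end{equation}
Both sequences are dominated by $C(1+|\log|t||)^3$ for $|h_kt|\le1$, owing to \eqref{eq:elementary}. The errors from \eqref{eq:error} and from the truncation in $\phi$ and $\psi$ are bounded by $h_k^\delta$ times a power of $|\log h_k|$. Passing to the limit in the definitions of $A$ and $B$, we find
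\[
Z(-t)=P_\theta[Z](t)\qquad\text{and}\qquad Z(t)=P_{1-\theta}[Z(-\,\cdot)](t)\qquad\text{for }t>0.
\]
In the variable $\lambda=\log t$, the operator $P_\theta P_{1-\theta}$ is the convolution with a probability density of Schwartz class, whose Fourier transform equals one only at the origin. Hence, the Fourier transform of $\lambda\mapsto Z(-e^\lambda)$ is supported at the origin. This function has at most linear growth and vanishes at $\lambda=0$, so it is linear. Using \eqref{eq:powers} and $\cot\pi\theta=\tan(\pi\alpha/2)$, we obtain $Z=cZ_0$ for some $c\in\R$.

By Taylor's theorem, the integrand in \eqref{eq:scaledE} tends to $\frac12(Z(t-1)-Z(t))^2$. Since $\int_\R\log^2|\frac t{t-1}|\,dt=\pi^2$ and $\int_0^1\log\frac t{1-t}\,dt=0$, we get $H=\frac12c^2\pi^2(1+\tan^2(\pi\alpha/2))$. This proves \eqref{eq:c0}.

\medskip

\textit{Step 3: The sign does not change.} Let $y_k=Y(-e^{-k})$ for $k\in\mathbb N$. By Step~2 and compactness, there is an $R$ with the following property: whenever $|y_k|\geq R$, the increments $y_k-y_{k-1}$ and $y_{k+1}-y_k$ have the same sign and modulus at least $c_0/2$. By Step~1 and \eqref{eq:log}, the sequence $(y_k)$ is unbounded, so there is a $k_0$ with $|y_{k_0}|\geq R$ and $|y_{k_0}|>|y_{k_0-1}|$. Replacing $W$ by $-W$ if necessary, we assume that $y_{k_0}>0$. By induction, $y_{k+1}-y_k\geq c_0/2$ for all $k\geq k_0$.

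Thus $Y(-h)\to\infty$ as $h\downarrow0$, and every limit of $Z_h$ is $\pm c_0Z_0$. The minus sign is excluded because $(y_k)$ is eventually increasing. Consequently, $Z_h\to c_0Z_0$ and $y_{k+1}-y_k\to c_0$, and \eqref{eq:log} gives $Y(t)\sim c_0|\log|t||$ as $t\to0$.

Since $\Psi(\xi)\sim\frac2p\sqrt{p-1}\,\xi^{p/2}$ as $\xi\to\infty$, we obtain \eqref{eq:K} with $K>0$ determined by $c_0=\frac2p\sqrt{p-1}\,K^{p/2}$. Finally, $c_0/\sqrt{F''(\bW(-h))}\sim\frac{2K}p|\log h|^{2/p-1}$, so \eqref{eq:fine} and the bound on the quotient follow from \eqref{eq:linearize}.
\end{proof}

It remains to recover the solution from its fractional gradient.

\begin{proof}[Proof of Theorem~\ref{th:trace}]
By Proposition~\ref{prop:reduction}\,$(i)$ and \eqref{eq:Lq}, we may assume that $\pa U\in L^q(\R)$ for all $q\in[1,\infty)$. Then \eqref{eq:FTC} provides a continuous representative of $U$, and $U(0)=0$. Subtracting \eqref{eq:FTC} at $0$ from \eqref{eq:FTC} at $h$ gives
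\[
U(h)=h^\alpha\int_\R\kappa'(t)\,\pa U(ht)\,dt,\qquad\kappa(t)=\frac{k_\alpha}\alpha\big(|t|^\alpha-|1-t|^\alpha\big).
\]
Note that $\int_\R\kappa'\,dt=0$ and $\kappa'(t)=O(|t|^{\alpha-2})$ at infinity. By Proposition~\ref{prop:reduction}\,$(i)$ and \eqref{eq:error}, $\pa U=\bW+c+O(|t|^\delta)$ on $(-1,1)$ with a constant $c$. Since $\delta<1-\alpha$ and $\bW(-h)$ grows at most like a power of $|\log h|$, we infer that
\begin{equation}\label{eq:recover}
h^{-\alpha}U(h)=\int_{\{|ht|<1/2\}}\kappa'(t)\big(\bW(ht)-\bW(-h)\big)\,dt+O(h^\delta).
\end{equation}
If $K=0$, then $U(h)=O(h^{\alpha+\delta})$ by the H\"older continuity of $\bW$. If $K\neq0$, we divide \eqref{eq:recover} by $|\log h|^{2/p-1}$ and use \eqref{eq:fine} with dominated convergence. An integration by parts and the classical integral
\[
\int_0^\infty\frac{(1+t)^\alpha-|1-t|^\alpha}t\,dt=\pi\tan\frac{\pi\alpha}2
\]
show that
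\[
\int_\R\kappa'Z_0\,dt=\mathrm{p.v.}\!\int_\R\frac{\kappa(t)}t\,dt-\pi\tan\Big(\frac{\pi\alpha}2\Big)\kappa(0)=\frac{2\pi k_\alpha}\alpha\tan\frac{\pi\alpha}2=\frac1{\mu_\alpha}.
\]
In both cases, $\T u(z)$ exists, and
\begin{equation}\label{eq:TK}
\T u(z)=\frac{2K}{p\mu_\alpha}N(z).
\end{equation}
By \eqref{eq:K} and Lemma~\ref{le:conservation}, $|K|$ is bounded independently of $z$, so $\T u\in L^p(\dO)$. The limit \eqref{eq:gradlimit} follows from \eqref{eq:K}, \eqref{eq:error} and Proposition~\ref{prop:reduction}\,$(ii)$.
\end{proof}

\section{The Pohozaev identity}\label{sec:pohozaev}

We compute the variation \eqref{eq:Pi} for an arbitrary vector field. Theorem~\ref{th:pohozaev} is the special case of dilations.

\begin{theorem}[Variation of the domain]\label{th:variation}
For every $X\in C_c^\infty(\R^n;\R^n)$,
\[
\Pi(X)=c_{\alpha,p}\int_{\dO}|\T u|^p\,X\cdot\nu\,dS.
\]
\end{theorem}

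\begin{proof}
Both sides are linear in $X$ and vanish for tangential fields, by Lemma~\ref{le:outward}. It therefore suffices to consider $X=X_\omega$ with $\omega>0$. Let $\rho=h^{1-\eta}$, where $\eta\in(0,1)$ is chosen below. We split the integral in \eqref{eq:defect} at $|d|=\rho$. By Lemma~\ref{le:away}, the part over $\{|d|>\rho\}$ is $O(h^\gamma\rho^{1-\gamma-\eps})$.

For the other part, fix $z$ as in Proposition~\ref{prop:reduction} and let $h'=h\omega(z)$. All error terms below are uniform in $z$. On the set where its arguments have modulus at most $R\geq1$, the function $\D$ is $(\gamma-1)$-H\"older continuous with constant $CR^p$. Hence, Proposition~\ref{prop:reduction}\,$(ii)$, \eqref{eq:DF} and \eqref{eq:error} give, after decreasing $\delta$,
\[
N(z)^{-p}\int_{-\rho}^\rho\D\big(w(z,t-h'),w(z,t)\big)\,dt=\int_{-\rho}^\rho\D_F\big(\bW(t-h'),\bW(t)\big)\,dt+O(\rho^{1+\delta}).
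\]
For $\rho<|t|<1+h'$, the integrand on the right is at most $C|t|^{-\eps'}(h/|t|)^\gamma$ by \eqref{eq:AB}. So the integral on the right differs from $E(h')$ by $O(h^\gamma\rho^{1-\gamma-\eps'})$. By Lemma~\ref{le:conservation}, the right-hand side equals
\[
Hh'+O(\rho^{1+\delta})+O(h^\gamma\rho^{1-\gamma-\eps'}).
\]
We now choose $\eta$ such that $(1-\eta)(1+\delta)>1$, and then $\eps$ such that $\eps,\eps'<\eta(\gamma-1)$. All errors are then $o(h)$.

From \eqref{eq:K} and \eqref{eq:TK}, we read off that $N(z)^pH=c_{\alpha,p}|\T u(z)|^p$. Since $N^p$ is integrable and $dx=(1+O(\rho))\,dt\,dS$ on $\{|d|<\rho\}$, integration over $\dO$ yields
\[
\int_{\R^n}\D(\tau_hw,w)\,dx=h\,c_{\alpha,p}\int_{\dO}|\T u|^p\omega\,dS+o(h).
\]
The claim follows from \eqref{eq:defect}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{th:pohozaev}]
Choose $X$ with $X(x)=x$ on a ball centered at the origin that contains $\overline\Omega$. For small $h$, we have $\tau_hu=u(e^h\,\cdot)$, and the $\alpha$-homogeneity of $\na$ gives
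\[
\F(\tau_hu)=\frac{e^{(\alpha p-n)h}}p\|w\|_p^p-e^{-nh}\int_\Omega f(e^{-h}x)u(x)\,dx.
\]
By \eqref{eq:EL}, $\|w\|_p^p=\int_\Omega fu\,dx$. Differentiating at $h=0$ and applying Theorem~\ref{th:variation} finishes the proof.
\end{proof}

\begin{remark}
a) If $n=1$, or if $\Omega$ is a ball and $f$ is radial, Theorem~\ref{th:trace} holds at every boundary point. In particular, the solution for $f\equiv1$ in a ball satisfies $|u|\sim c\,d^\alpha|\log d|^{2/p-1}$ at the boundary, with a constant $c>0$.

b) In general, we obtain the limit only at almost every boundary point. We do not know whether the exceptional set can be non-empty for $n\geq2$, or whether $\T u$ is continuous.
\end{remark}

\end{document}
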